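\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\U}{\mathbb U}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathcal R}
\newcommand{\PP}{\mathcal P}
\newcommand{\N}{\nabla}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Minimal surfaces of constant curvature]
{\sc Minimal surfaces of constant curvature and the K\"ahler angle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We classify the minimal surfaces of constant Gaussian curvature in
  the complex projective and complex hyperbolic spaces of every
  dimension, without any global hypothesis.  Ohnita had classified
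  them under the assumption that the K\"ahler angle is constant, and
  Kenmotsu and Masuda in complex dimension two.  We also prove that no
  compact symmetric space contains a piece of a minimal surface of
  constant negative curvature.  This extends theorems of Calabi and
  Bryant.  The proofs rest on the prolongation of an over-determined
  system to an algebraic set of jets.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{GMS} Grifone, Muzsnay and Saab treat the linearization of a
$3$-web as an over-determined differential system.  They prolong it
until its symbol vanishes.  The solutions then lie in an algebraic set,
and the points of this set can in turn be integrated to solutions.  A
differential problem is thus replaced by a problem about polynomials.

We apply this idea to another over-determined problem, that of finding
the minimal surfaces of constant curvature in a symmetric space.  Here
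the number of unknowns is arbitrary, so one cannot hope to compute the
polynomials.  We use instead the shape of one equation at each order.
It shows that the system is of finite type, that its algebraic set is
compact, and that every real point of this set defines a complete
surface.  In negative curvature there are then enough complete
solutions to force the holomorphic differentials of a suitable limit
surface to vanish, and this gives the obstructions we need.

\section{Introduction to the problem of minimal surfaces of constant
  curvature}

Let $M$ be a connected surface with a metric of constant curvature $K$.
We do not suppose that $M$ is complete.  The problem is to find the
minimal isometric immersions of $M$ into a given symmetric space.

For real space forms it was solved by Bryant \cite{Br}, who showed in
particular that $K<0$ cannot occur in a sphere.  For complex space
forms, the holomorphic curves were determined by Calabi \cite{Ca}.  In
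$\C P^n$ the closed minimal spheres of constant curvature were found by
Bando and Ohnita \cite{BO} and by Bolton, Jensen, Rigoli and Woodward
\cite{BJRW}, and the flat totally real surfaces by Kenmotsu \cite{Ke}.
Chi and Zheng \cite{CZ} treated the surfaces which belong to the Frenet
frame of a holomorphic curve.

A surface in a K\"ahler manifold has a {\it K\"ahler angle}, whose
cosine is the ratio of the K\"ahler form to the area form.  Ohnita
\cite{Oh} gave the local classification in $\C P^n$ and $\C H^n$ when
this angle is constant.  The remaining question was whether constant
curvature forces it to be constant.  Kenmotsu and Masuda \cite{KM}
proved that it does for $n=2$.  To our knowledge the question has
remained open for $n\geq 3$, and even the existence of a minimal surface
with constant $K<0$ in $\C P^n$ was not excluded.  For related problems
on submanifolds of higher dimension, which we do not consider, see
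\cite{Fr} and \cite{QT}.

We give $\C P^n$ and $\C H^n$ the holomorphic sectional curvatures $4$
and $-4$.  We prove two theorems.

\begin{theorem}\label{thA}
  Let $N$ be a Riemannian locally symmetric space of nonnegative
  sectional curvature.  If there is a nonconstant harmonic map $M\to N$
  of constant energy density, then $K\geq 0$.  In particular, no open
  piece of a hyperbolic plane has a minimal isometric immersion into a
  compact symmetric space.
\end{theorem}

\begin{theorem}\label{thB}
  Every minimal isometric immersion $\varphi$ of $M$ into $\C P^n$ or
  $\C H^n$ has constant K\"ahler angle.  Locally and up to isometries,
  it is one of the following.
  \begin{enumerate}
  \item In $\C P^n$, the $p$-th member of the Veronese sequence of a
    linear subspace $\C P^m$, $0\leq p\leq m$, with $K=4/(m+2p(m-p))$.
  \item In $\C P^n$, a flat totally real surface
    \[
      \varphi(z)=\Bigl[\,r_l\,
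      e^{(\zeta_lz-\bar\zeta_l\bar z)/\sqrt2}\,\Bigr]_{l=0,\dots,n},
    \]
    where $r_l\geq0$, $|\zeta_l|=1$, $\sum r_l^2=1$ and
    $\sum r_l^2\zeta_l=\sum r_l^2\zeta_l^2=0$.
  \item In $\C H^n$, a totally geodesic $\C H^1$, with $K=-4$, or a
    totally geodesic $\RR H^2$, with $K=-1$.
  \end{enumerate}
\end{theorem}

Besides the idea of \cite{GMS}, we borrow several tools.  The
polarization of Hermitian identities is due to Calabi \cite{Ca} (see
also \cite{Um}).  Rescaling at a general boundary point is familiar
from the study of holomorphic isometries \cite{Mo,CM}.  Section 6
combines a lattice argument of Turrittin and Katz \cite{Ka} with the
Grassmannian model of harmonic maps \cite{Uh,Se} and the bounded powers
criterion of \cite{APW}.  The flat case imitates the proof of Cram\'er's
theorem on the factors of a Gaussian law, with the tau functions of the
Toda lattice \cite{UT} in place of characteristic functions.

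\section{Notations and definitions}

Since the problem is local, we take $N$ to be a simply connected
Riemannian symmetric space, for the moment of any type.  We write
$N=G/H$, where $G$ is the product of the translation group of the
Euclidean factor and of the connected isometry groups of the irreducible
factors.  The isotropy group $H$ of the base point $o$ is compact and
connected.  Let $\mathfrak g=\mathfrak h\oplus\mathfrak p$ with
$\mathfrak p=T_oN$, and $d=\dim N$.  The metric and the curvature tensor
$R$ are extended to $\mathfrak p^{\C}$ by complex linearity, and
$|X|^2=\langle X,\bar X\rangle$.

Let $M_K$ be the complete simply connected surface of curvature $K$.  In
a conformal coordinate its metric is $\rho|dz|^2$, with
\[
  \partial\db\log\rho=\kappa\rho,\qquad \kappa:=-K/2 .
\]
A coordinate centered at a point is called {\it standard} if
$\rho=(1+K|z|^2/4)^{-2}$.  After rescaling the metric of $M$, a
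nonconstant harmonic map of constant energy density satisfies
\begin{equation}\label{S}
  \N_{\bar z}\varphi_z=0,\qquad
  2\langle\varphi_z,\varphi_{\bar z}\rangle=\rho .
\end{equation}
By a {\it solution} we mean a smooth solution of (\ref{S}).  Being
harmonic, it is real analytic.  The minimal isometric immersions are the
conformal solutions, those with $\langle\varphi_z,\varphi_z\rangle=0$.

\begin{definition}
  Let $e=\rho^{-1/2}\partial_z$, and let $g\in G$ satisfy
  $g\,o=\varphi(p)$.  The {\rm jet} of $\varphi$ at $(p,g)$ is the
  sequence
  \[
    a_j=\frac1{j!}\,g^{-1}(\N^jd\varphi)_p(e,\dots,e)
    \in\mathfrak p^{\C},\qquad j\geq0 .
  \]
\end{definition}

In a standard coordinate centered at $p$ the Christoffel symbol
$\partial\log\rho$ is divisible by $\bar z$, so that
$j!\,a_j=g^{-1}(\N_z)^j\varphi_z(0)$.

\begin{lemma}\label{polar}
  Let $\zeta(z)=(z,f_1(z),\dots,f_r(z))$ be holomorphic on a disc, and
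  let $Z\subset\C^{r+1}$ be the Zariski closure of its image.
  \begin{enumerate}
  \item If a polynomial $P$ satisfies
    $P(\zeta(z),\overline{\zeta(z)})\equiv0$, then $P$ vanishes on
    $Z\times\bar Z$.
  \item If a polynomial $h$ satisfies $h(\zeta(z))\not\equiv0$, then $Z$
    has a point where $h\neq0$ and the first coordinate is real.
  \end{enumerate}
\end{lemma}

Indeed, $P(\zeta(z),\overline{\zeta(z')})$ is holomorphic in
$(z,\bar z')$ and vanishes for $z=z'$, hence identically.  This gives
(1).  The image of $Z\cap\{h\neq0\}$ by the first coordinate is an
infinite constructible subset of $\C$.  Its complement is therefore
finite, which gives (2). $\Box$

\section{The prolonged system}

Take a germ of solution in a standard coordinate, and extend it
holomorphically to independent variables $z$ and $w=\bar z$.  Trivialize
the pull-back of $TN$ by parallel transport, first along the $z$-axis
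and then along the lines $z=\mathrm{const}$.  The metric and $R$ have
constant coefficients in this trivialization, and $\N_w=\partial_w$,
$\N_z=\partial_z+\alpha$ with $\alpha(z,0)=0$.  Harmonicity gives
$\varphi_z=a(z):=\sum a_jz^j$.  For $b:=\varphi_w$ we have $\N_zb=0$ and
$-\partial_w\alpha=R(a,b)$.  Hence
\begin{equation}\label{b}
  \partial_zb=R\Bigl(a,\int_0^wb\,dw\Bigr)b,\qquad
  b(0,w)=\bar a(w):=\sum\bar a_jw^j .
\end{equation}
The second equation of (\ref{S}) becomes
\begin{equation}\label{A}
  2\langle a(z),b(z,w)\rangle=(1+Kzw/4)^{-2}.
\end{equation}

For an arbitrary sequence $(a_j)$, equation (\ref{b}) has a unique
formal solution $b$, whose coefficients are polynomials in the $a_j$ and
$\bar a_j$.  We denote by $\A$ the real algebraic set of the sequences
which satisfy (\ref{A}).  By (\ref{b}), the coefficient of $z^iw^m$ in
$b$, for $1\leq i\leq m$, involves only the $a_j,\bar a_j$ with $j<m$.
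So the coefficient of $z^mw^m$ in (\ref{A}) is an equation of the form
\begin{equation}\label{norm}
  |a_m|^2=Q_m(a_0,\bar a_0,\dots,a_{m-1},\bar a_{m-1}),
\end{equation}
where $Q_m$ is a polynomial.

\begin{proposition}\label{ext}
  The jets of the germs of solutions are exactly the points of $\A$.
  Every germ extends to a solution on $M_K$.  After composition with
  elements of $G$, every sequence of solutions on $M_K$ has a
  subsequence which converges smoothly on compact sets.
\end{proposition}

{\it Proof.}  Let $(a_j)\in\A$.  Choose $C>0$ with
$|R(X,Y)Z|\leq2C^2|X||Y||Z|$, and put
$\Phi(z)=\sum|a_j|z^{j+1}/(j+1)$.  The series
\[
  \hat b=\Phi'(w)\bigl(1-C^2\Phi(z)\Phi(w)\bigr)^{-2}
\]
satisfies $\partial_z\hat b=2C^2\Phi'(z)\,\hat b\int_0^w\hat b\,dw$ and
$\hat b(0,w)=\Phi'(w)$.  Therefore $\hat b-\Phi'(w)$ majorizes
$b-\bar a(w)$.  With $h_m=\sqrt{m+1}\,(|K|/4)^{m/2}$, equation (\ref{A})
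gives
\[
  |a_m|^2\leq h_m^2+\sum_{j\geq1}(j+1)C^{2j}
  \bigl([z^m]\,\Phi'\Phi^j\bigr)^2 .
\]
Taking square roots, we see that $\Phi'$ is majorized by
$h+2C\Phi\Phi'/(1-2C\Phi)$, where $h=\sum h_mz^m$.  The coefficient of
$z^m$ in this last series involves only $a_0,\dots,a_{m-1}$.  By
induction, $\Phi$ is majorized by the solution of
\[
  Y'=h\,\frac{1-2CY}{1-4CY},\qquad Y(0)=0 .
\]
Thus $a(z)$ converges, with a bound and on a disc which depend only on
$N$ and $K$.

Take a complexified analytic chart of $N$ at $o$.  Solving an ordinary
differential equation, we find the holomorphic curve $f(z)$ issuing from
$o$ whose velocity is $a(z)$ in a parallel frame.  The Goursat problem
\[
  \varphi_{zw}+\Gamma(\varphi)(\varphi_z,\varphi_w)=0,\qquad
  \varphi(z,0)=f(z),\quad\varphi(0,w)=\overline{f(\bar w)}
\]
has a unique holomorphic solution, by successive approximations, on a
bidisc of uniform size and with uniform bounds.  By uniqueness it is
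real for $w=\bar z$.  We obtain a harmonic map with jet $(a_j)$, and it
satisfies (\ref{S}) by (\ref{A}).

Uniqueness also shows that a germ is determined by its jet and by $g$.
So every germ is defined on a disc of fixed radius.  It can be continued
along every path, and it extends to $M_K$ by the monodromy theorem.  The
last assertion follows from the uniform bounds. $\Box$

\medskip

From here to the end of Section 6 we suppose that $K<0$.  We take for
$M_K$ the half-plane $\U=\{z=x+iy:y>0\}$, with $\rho=1/(|K|y^2)$.  The
field $e$ is invariant under the group $\mathrm{Aff}$ of the isometries
$z\mapsto sz+t$, $s>0$, $t\in\RR$.

\begin{definition}
  A solution on $\U$ is {\rm recurrent} if it belongs to a minimal
  nonempty closed set of solutions invariant under
  $\mathrm{Aff}\times G$.
\end{definition}

The solutions with $\varphi(i)=o$ form a compact set which meets every
orbit.  By Zorn's lemma, the closure of every orbit contains a recurrent
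solution.

We fix a recurrent solution $\varphi$, with minimal set $\mathfrak M$.
Its jet is a function on the connected analytic manifold
\[
  \PP=\{(z,g)\in\U\times G:\ g\,o=\varphi(z)\},
\]
which is a principal $H$-bundle with connection.  If $P$ is a polynomial
in the components of the $a_j,\bar a_j$ and $\psi$ is any solution, we
write $P_\psi$ for the corresponding function on the bundle of $\psi$.
These functions are bounded, uniformly in $\psi$.  The condition
$P_\psi\equiv0$ is closed and invariant, so that
\begin{equation}\label{rec}
  P_\psi\equiv0\ \text{ for one }\psi\in\mathfrak M
  \quad\Longrightarrow\quad P_\varphi\equiv0 .
\end{equation}

Let $\R_m$ be the $\C$-algebra of functions on $\PP$ generated by the
components of $a_j,\bar a_j$ for $j\leq m$, and let $\R=\bigcup\R_m$.
These are integral domains, with fields of fractions $\F_m$ and $\F$.
Let $D$ and $\bar D$ be the horizontal lifts of $e$ and $\bar e$.  By
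the Ricci identity, harmonicity and $\N R=0$, we have
\begin{equation}\label{D}
  Da_j=(j+1)a_{j+1}+\mathrm{const}\cdot a_j,\qquad
  \bar Da_j=\text{a polynomial in }a_0,\dots,a_j,\bar a_0 .
\end{equation}
The vertical fields $X\in\mathfrak h$ act linearly on each $a_j$.  All
these formulas are the same for every solution.

\begin{proposition}\label{finite}
  The system is of finite type along $\varphi$: there are $m\leq2d$ and
  a nonzero real element $p\in\R_m$ such that $\R\subset\R_m[1/p]$.
\end{proposition}

{\it Proof.}  Let $I_m$ be the ideal of the polynomial relations between
the generators of $\R_m$, and consider its symbol
\[
  g_m=\Bigl\{(u,v)\in\F_m^d\oplus\F_m^d:\
  \frac{\partial P}{\partial a_m}u+\frac{\partial P}{\partial\bar a_m}v=0
  \text{ for all }P\in I_m\Bigr\}.
\]
Its dimension $t_m$ is the transcendence degree of $\F_m$ over
$\F_{m-1}$, where $\F_{-1}=\C$.  Let $u_1,\dots,u_k$ be a basis of
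$\{u:(u,0)\in g_m\}$.  Since $I_m$ is stable under conjugation, the
vectors $(0,\bar u_i)$ also lie in $g_m$.  So $2k\leq t_m$.

By (\ref{D}), the relations $DP=0$, $P\in I_m$, form an inhomogeneous
linear system for $a_{m+1}$ with coefficients in $\F_m$.  Hence
\[
  a_{m+1}=u_0+\xi_1u_1+\dots+\xi_ku_k,\qquad u_0\in\F_m^d,
\]
and $\F_{m+1}=\F_m(\xi_i,\bar\xi_i)$.  If $k>0$, equation (\ref{norm})
for $a_{m+1}$ is a polynomial relation over $\F_m$ between the $\xi_i$
and the $\bar\xi_i$.  It is not trivial, because the coefficient of
$\xi_1\bar\xi_1$ is $|u_1|^2\neq0$.  Thus $t_{m+1}<2k\leq t_m$.

As $t_0\leq2d$, we reach $k=0$ for some $m\leq2d$.  The components of
$a_{m+1}$ then lie in $\R_m[1/p]$ for a suitable real $p$.  This ring is
stable under $D$ and $\bar D$, so it contains $\R$. $\Box$

\begin{lemma}\label{xy}
  The functions $x$ and $y$ are algebraically independent over $\F$.
\end{lemma}

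Indeed, suppose that $\sum x^iy^j(P_{ij})_\varphi=0$, where we keep only
the terms with $(P_{ij})_\varphi\neq0$.  Let $(I,J)$ be the largest
index in the lexicographic order.  Write the relation for
$\varphi(z+t)$, divide it by $t^I$ and let $t\to\infty$.  By Proposition
\ref{ext} we get $\psi\in\mathfrak M$ with $\sum_jy^j(P_{Ij})_\psi=0$.
Now write this relation for $\psi(sz)$, divide by $s^J$ and let
$s\to\infty$.  We get a member of $\mathfrak M$ on which $P_{IJ}$
vanishes, contrary to (\ref{rec}). $\Box$

\section{The first obstruction}

The jet of a recurrent solution cannot produce a nonzero holomorphic
differential $q\,dz^k$.

\begin{proposition}\label{key}
  Let $q$ be holomorphic on a disc in $\U$.  If $y^kq\in\F$ for some
  integer $k\geq1$, then $q=0$.
\end{proposition}

{\it Proof.}  Write $y^kq=P_\varphi/Q_\varphi$.  We shall use the other
points of the algebraic set to continue $q$ across the real axis.

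\smallskip

{\it 1. A family of solutions.}  By Proposition \ref{finite}, $\R[1/p]$
is the complexified coordinate ring of an irreducible real affine
variety $V$.  Let $\xi$ be a real point of $V$ with $Q(\xi)\neq0$, and
let $z_0\in\U$.  The sequence $a_j(\xi)$ belongs to $\A$, so it is the
jet at $z_0$ of a solution $\psi$ defined on all of $\U$.

Every polynomial relation satisfied by the jet of $\varphi$ holds
identically for $\psi$.  In fact, the ideal of these relations is stable
under $D$, $\bar D$ and $\mathfrak h$.  So each relation gives an
analytic function on the bundle of $\psi$ which vanishes to infinite
order at one point.

The function $y^{-k}P_\varphi/Q_\varphi$ is killed by $\mathfrak h$ and
by $\bar D$, and these properties are expressed by such relations.  They
therefore hold for $q_\psi:=y^{-k}P_\psi/Q_\psi$.  It follows that
$q_\psi$ is a meromorphic function on the whole of $\U$.  To see this
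near a given point, choose a local analytic section on which
$Q_\psi\not\equiv0$ and complexify.  The quotient does not depend on
$w$, and we may give $w$ a general constant value.  In the same way
$q=q_\varphi$ is meromorphic on $\U$.

By differentiation, there are $c_j\in\R[1/Q]$ such that
\[
  q_\psi^{(j)}(z_0)=y_0^{-k-j}c_j(\xi),\qquad y_0=\mathrm{Im}\,z_0 .
\]

\smallskip

{\it 2. Algebraic independence.}  Suppose that $q$ is not constant.  Its
derivatives lie in $\F(y)$, which has finite transcendence degree.  Let
$r\geq1$ be the least integer for which there is a relation with
constant coefficients
\begin{equation}\label{ode}
  \Pi(q,q',\dots,q^{(r)})=0 .
\end{equation}
We take $\Pi$ of least degree in $q^{(r)}$, so that
$\Pi_r:=\partial\Pi/\partial q^{(r)}$ is not zero in $\F(y)$.  By Lemma
\ref{xy}, $\F(y)$ is the function field of the product of $V$ with a
line.  Hence (\ref{ode}) splits, according to the powers of $y$, into
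relations on the jet, and every $q_\psi$ satisfies it.

By the same lemma $z$ is transcendental over $\F(y)$.  So
$z,q,\dots,q^{(r-1)}$ are algebraically independent over $\C$.  By Lemma
\ref{polar}, these functions and their conjugates are still
algebraically independent.  In particular, so are $y$ and the real and
imaginary parts of $q,\dots,q^{(r-1)}$.  This means that the real
rational map
\[
  \Psi(\xi,y)=\bigl(y,\ y^{-k}c_0(\xi),\dots,
  y^{-k-r+1}c_{r-1}(\xi)\bigr)\in\RR\times\C^r=\RR^{2r+1}
\]
is dominant.

\smallskip

{\it 3. Continuation.}  There is a nonempty Zariski open set on which
$V$ is smooth, $Q\neq0$, $\Pi_r\neq0$ and $\Psi$ is a submersion.  The
image of $\PP$ by the jet and $y$ is Zariski dense, so it meets this
set.  Let $(\xi_0,y_0)$ be a point of the intersection, coming from
$z_0\in\U$.  The map $\Psi$ has a real local section through this point.
Hence for small $\varepsilon>0$ there is a real point $\xi$ close to
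$\xi_0$ whose solution $\psi$ satisfies
\[
  q_\psi^{(j)}(z_0)=q^{(j)}(z_0-i\varepsilon),\qquad0\leq j<r .
\]
Both $q_\psi(z)$ and $q(z-i\varepsilon)$ solve (\ref{ode}), and their
$r$-th derivatives at $z_0$ are close to $q^{(r)}(z_0)$.  Since
$\Pi_r\neq0$, they solve the same equation in normal form with the same
initial values.  They are therefore equal.  But $q_\psi$ is meromorphic
on $\U$.  Consequently $q$ extends meromorphically to
$\{y>-\varepsilon\}$.  This conclusion also holds when $q$ is constant.

\smallskip

{\it 4. Passage to the boundary.}  Choose a real number $t$ which is not
a pole of $q$, and put $\varphi_s(z)=\varphi(sz+t)$.  Then
\[
  P_{\varphi_s}=(sy)^k\,q(sz+t)\,Q_{\varphi_s}\longrightarrow0
  \qquad(s\to0),
\]
uniformly over compact subsets of $\U$.  So $P$ vanishes on a member of
$\mathfrak M$, and (\ref{rec}) gives $q=0$. $\Box$

\section{Second obstruction}

We now suppose in addition that $N$ has nonnegative curvature.  The
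components of $\varphi_z$ in the Euclidean factor are holomorphic, and
they vanish by Proposition \ref{key}.

Fix a compact irreducible factor $N_i$, and let $G$ act unitarily on
$\C^\nu$ by the adjoint representation of this factor.  In this
representation the Maurer--Cartan form of $G$, pulled back to $\PP$, is
$\omega_{\mathfrak h}+A\,dz-A^*d\bar z$.  The entries of $yA$ lie in
$\R$, and $\tr AA^*$ is a positive constant multiple of the contribution
of $N_i$ to $\langle\varphi_z,\varphi_{\bar z}\rangle$.

In this section $\partial$ and $\db$ also denote their horizontal lifts
to $\PP$.  Since $\varphi$ is harmonic, the connection
\[
  d+\omega_{\mathfrak h}+\lambda^{-1}A\,dz-\lambda A^*d\bar z
\]
is flat for every $\lambda\neq0$.  Its components are
\[
  T=\partial+\lambda^{-1}A,\qquad\bar T=\db-\lambda A^*,\qquad
  T_X=X+\omega_{\mathfrak h}(X)\quad(X\in\mathfrak h).
\]
Put $\mathcal K=\F(y)$.  By Lemma \ref{xy} there is a derivation
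$\delta$ of $\mathcal K$ with $\delta y=y$ whose kernel is $\F$.
Flatness and homogeneity in $y$ give
\begin{equation}\label{comm}
  [T_X,T]=0,\qquad[\bar T,T]=\sum_\alpha f_\alpha T_{X_\alpha},\qquad
  [\delta,T]=-T,
\end{equation}
where $(X_\alpha)$ is a basis of $\mathfrak h$ and
$f_\alpha\in\mathcal K$.

\begin{lemma}\label{bounded}
  There is an integer $s\geq0$ such that
  $T^j\C^\nu\subset\lambda^{-s}\mathcal K[\lambda]^\nu$ for all
  $j\geq0$.
\end{lemma}

{\it Proof.}  For each vector $v$ of a basis of $\C^\nu$, take the first
linear relation $T^lv=\sum_{j<l}c_jT^jv$ over $\mathcal K((\lambda))$.
If none of the coefficients has a pole at $\lambda=0$, then the
$\mathcal K[[\lambda]]$-module generated by $v,\dots,T^{l-1}v$ is stable
under $T$ for each $v$, and the lemma follows.

Otherwise let $r/m>0$ be the largest of the numbers
$-\mathrm{ord}_\lambda(c_j)/(l-j)$, over all $v$ and $j$.  Put
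$\lambda=\mu^m$ and $\mathcal O=\mathcal K[[\mu]]$.  For each $v$, the
$\mathcal O$-module generated by the $(\mu^rT)^jv$, $j<l$, is stable
under $\mu^rT$.  Modulo $\mu$, this operator acts on it linearly, by a
companion matrix.  For a vector $v$ which realizes the maximum, the
matrix is not nilpotent, so $(\mu^rT)^jv$ does not tend to $0$ in the
$\mu$-adic topology.

It follows that $\Lambda=\sum_j(\mu^rT)^j\mathcal O^\nu$ is a free
$\mathcal O$-module of rank $\nu$, and that $\mu^rT$ induces on
$\Lambda/\mu\Lambda$ a $\mathcal K$-linear map $S$ which is not
nilpotent.  The operators $T_X$, $\bar T$ and $\delta$ preserve
$\mathcal O^\nu$.  By (\ref{comm}) and induction on $j$ they preserve
$\Lambda$, and on $\Lambda/\mu\Lambda$ we have
\[
  [T_X,S]=0,\qquad[\bar T,S]=0,\qquad[\delta,S]=-S .
\]
Thus, for $k\geq1$, the element $q=\tr S^k$ of $\mathcal K$ satisfies
$Xq=0$, $\db q=0$ and $\delta(y^kq)=0$.  Away from its singularities it
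is a holomorphic function of $z$, and $y^kq\in\F$.  By Proposition
\ref{key} all these traces vanish.  So $S$ is nilpotent, a
contradiction. $\Box$

\begin{lemma}\label{pluck}
  Near a general point of $\U$ there is a nowhere vanishing holomorphic
  map $F$ into a finite dimensional Hermitian space such that
  $\tr AA^*=\partial\db\log|F|^2$.
\end{lemma}

{\it Proof.}  Let $W_0=\mathcal K[\lambda]^\nu$ and $W=\sum_jT^jW_0$.
Lemma \ref{bounded} gives
\[
  \lambda^sW_0\subset\lambda^sW\subset W_0\subset W
  \subset\lambda^{-s}W_0 .
\]
On a dense open subset of $\PP$ these spaces define subbundles of the
trivial bundle with fibre $\C[\lambda,\lambda^{-1}]^\nu$.  By
(\ref{comm}), $W$ and $\lambda^sW$ are stable under $T$, $\bar T$ and
$T_X$, so they are parallel.  We restrict all the bundles to a local
section of $\PP$.

The connection preserves the Hermitian product of $L^2(|\lambda|=1)$.
Hence the orthogonal complement $E$ of $\lambda^sW$ in $W$ is a flat
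unitary bundle of finite rank.  Its subbundle $E_0=E\cap W_0$ is
holomorphic, because $\bar T$ and the $T_X$ preserve $W_0$.  The second
fundamental form of $E_0$ is the restriction of the map
\[
  W_0\longrightarrow W_0^\perp,\qquad
  v(\lambda)\longmapsto\lambda^{-1}Av(0).
\]
This map vanishes on the parallel subbundle $\lambda^sW$.  So its
restriction to $E_0$ has squared Hilbert--Schmidt norm $\tr AA^*$.  For
a holomorphic subbundle of a flat unitary bundle, that squared norm is
$\partial\db\log|F|^2$, where $F$ is the exterior product of a
holomorphic frame. $\Box$

\medskip

{\it Proof of Theorem \ref{thA}.}  Suppose that there is a germ of
solution with $K<0$.  By Proposition \ref{ext} there is a solution on
$\U$, and hence a recurrent one.  Apply Lemma \ref{pluck} to each compact
factor.  On some disc we get $\rho=\sum c_i\,\partial\db\log|F_i|^2$
with constants $c_i>0$, that is
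\[
  \prod_j|F_j|^4=|K|\,y^2\sum_ic_i\,|F_i\wedge F_i'|^2
  \prod_{j\neq i}|F_j|^4 .
\]
This is a polynomial relation between $(z,F_i,F_i')$ and the conjugate
functions.  By Lemma \ref{polar} it holds at a point of the Zariski
closure where $y=0$ and all the $F_i$ are nonzero.  At that point the
left side is positive and the right side is zero. $\Box$

\section{The classification theorem}

We regard a point of $\C P^n$ as a line in $\C^{n+1}$, and a point of
$\C H^n$ as a negative line for a Hermitian form of signature $(n,1)$.
Hermitian products $(\ ,\ )$ are linear in the first variable.

A harmonic map $L_0$ into $\C P^n$ has a harmonic sequence of lines
$L_j$, indexed by an interval of $\mathbb Z$ (see \cite{BJRW,BW}).
Consecutive lines are orthogonal.  On any finite range of indices, and
near a general point, they have sections $f_j$ such that
\begin{equation}\label{seq}
  \partial f_j=f_{j+1}+(\partial\log h_j)f_j,\qquad
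  \db f_j=-\gamma_{j-1}f_{j-1},\qquad
  \partial\db\log h_j=\gamma_j-\gamma_{j-1}.
\end{equation}
Here $h_j=(f_j,f_j)$ and $\gamma_j=h_{j+1}/h_j$.  We put $f_j=0$ outside
the interval, and $\gamma_j=0$ if $j$ or $j+1$ is outside it.  Whenever
$\gamma_j\not\equiv0$ we have the Toda equation
\begin{equation}\label{toda}
  \partial\db\log\gamma_j=\gamma_{j+1}-2\gamma_j+\gamma_{j-1}.
\end{equation}
For an isometric immersion, $\rho=\gamma_0+\gamma_{-1}$ and
$L_1\perp L_{-1}$.

\subsection*{The projective space}
The case $K<0$ is excluded by Theorem \ref{thA}.  If $K>0$, Proposition
\ref{ext} extends each germ to the whole sphere, and the extension is
conformal by analyticity.  By \cite{BO,BJRW}, a linearly full minimal
immersion of a closed sphere of constant curvature into $\C P^m$ is
congruent to a member of the Veronese sequence, and the $p$-th member
has curvature $4/(m+2p(m-p))$.  This is case (1) of Theorem \ref{thB}.

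Let now $K=0$.  We may suppose that $\varphi$ is defined on $\C$, with
$\rho=1$.  We call a series $\sum c_{jk}z^jw^k$ {\it positive} if all
the finite principal submatrices of $(c_{jk})$ are Hermitian positive
semidefinite.  A product of positive series is positive.

\begin{lemma}\label{pos}
  For $i=0$ and $i=-1$, the Taylor series of
  $\tau_i(z,w)=\exp\int_0^z\!\int_0^w\gamma_i$ is positive.
\end{lemma}

The computation is given in the Appendix.  Since
$\tau_i(z,0)=\tau_i(0,w)=1$, the series $\tau_i-1$ are also positive.
Moreover $\tau_0\tau_{-1}=e^{zw}$.  Hence
$e^{zw}-\tau_0=\tau_0(\tau_{-1}-1)$ is positive, and so is
$e^{zw}-\tau_{-1}$.  The coefficients of each $\tau_i$ therefore satisfy
$c_{jj}\leq1/j!$ and $|c_{jk}|\leq(j!\,k!)^{-1/2}$.  So the $\tau_i$ are
entire, with $|\tau_i|\leq2e^{|z|^2+|w|^2}$.  They have no zeros, since
their product has none.  By the Borel--Carath\'eodory inequality,
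$\log\tau_i$ is a polynomial of degree at most $2$.  Thus $\gamma_0$ and
$\gamma_{-1}$ are constant.

By (\ref{toda}), the $\gamma_j$ form an arithmetic progression as long
as the sequence continues.  If $\gamma_0\neq\gamma_{-1}$, the sequence
would end on one side only, because the $\gamma_j$ are nonnegative.  But
a sequence which ends is the Frenet frame of a holomorphic or
antiholomorphic curve, and is finite.  Hence $\gamma_j=1/2$ for all
$j\in\mathbb Z$.

The bundle $L_0$ is then flat, and we can take $h_0=1$ on $\C$.  The
unit vectors $n_j=2^{j/2}f_j$ satisfy $\sqrt2\,\partial n_j=n_{j+1}$ and
$\sqrt2\,\db n_j=-n_{j-1}$.  For $G_{jk}=(n_j,n_k)$ this gives
\[
  \sqrt2\,\partial G_{jk}=G_{j+1,k}-G_{j,k-1},\qquad
  \sqrt2\,\db G_{jk}=G_{j,k+1}-G_{j-1,k}.
\]
Suppose that the $G_{jk}$ with $j-k=m$ are all equal to one constant, as
they are for $m=0$.  Then those with $j-k=m+1$ are equal to each other
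and holomorphic.  Being bounded, they are constant.  So
$n_j\mapsto n_{j+1}$ defines a unitary operator $U$ on the span of the
$n_j$.  By the differential equations, this span and $U$ do not depend
on $z$, and
\[
  n_0(z)=\exp\bigl((zU-\bar zU^{-1})/\sqrt2\,\bigr)\,n_0(0).
\]
Diagonalizing $U$, and using $G_{10}=G_{1,-1}=0$, we obtain case (2).

\subsection*{The hyperbolic space}
Here $K<0$ by the Gauss equation, and we may suppose that $\varphi$ is
defined on $\U$.  Let $u$ and $v$ be the $(1,0)$ and $(0,1)$ parts of
$d\varphi$, regarded as a form with values in
$\varphi^*T^{1,0}=\mathrm{Hom}(L_0,L_0^\perp)$.  Let $\N'$ and $\N''$ be
the two parts of the covariant derivative of tensors, whose components
we take in the frame $e,\bar e$.  We have
\[
  \N''u=0,\qquad\N'v=0,\qquad(u,v)=0,\qquad|u|^2+|v|^2=1 .
\]
For a tensor $t$ of type $dz^pd\bar z^{p'}$ with values in this bundle,
the Ricci identity is
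\begin{equation}\label{ricci}
  (\N''\N'-\N'\N'')\,t=\bigl(|u|^2-|v|^2-(p-p')\kappa\bigr)t
  +(t,u)u-(t,v)v .
\end{equation}
Applying $\N''\N'$ to $|u|^2+|v|^2=1$, we find
\begin{equation}\label{gauss}
  |\N'u|^2+|\N''v|^2=\kappa-2+6|u|^2|v|^2 .
\end{equation}

\begin{lemma}\label{hyp}
  If $\varphi$ is recurrent, then either $\kappa=1/2$, or $\kappa=2$
  and one of $u$, $v$ vanishes identically.
\end{lemma}

{\it Proof.}  Put $u_j=(\N')^ju$ and $v_j=(\N'')^jv$.  We first show, by
the induction of \cite{EW}, that $(u_i,v_j)=0$ for all $i,j$.  Suppose
that this holds for $i+j<m$.  Differentiating, we see that the products
with $i+j=m$ are equal up to sign.  By (\ref{ricci}), $\N''u_m$ is a
combination of $u_0,\dots,u_{m-1}$.  So $(u_m,v)$ is a holomorphic
differential of degree $m+2$.  Its component lies in $\R$, and it
vanishes by Proposition \ref{key}.

Near a general point, orthogonalize the $u_j$ and the $v_j$.  We obtain
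mutually orthogonal lines $L_{-r},\dots,L_s$, all positive except $L_0$.
By construction and (\ref{ricci}), $\partial L_j\subset L_j+L_{j+1}$ and
$\db L_j\subset L_j+L_{j-1}$.  Their sum is therefore a constant space,
of dimension $l=r+s+1$.  Starting from a holomorphic section $f=f_{-r}$,
we get sections which satisfy (\ref{seq}) and (\ref{toda}), with
absolute values under the logarithms.  Now $\gamma_0=-\rho|u|^2$ and
$\gamma_{-1}=-\rho|v|^2$, and the other $\gamma_j$ with $-r\leq j<s$ are
positive.  Each $\gamma_j/\rho$ is a rational expression in the Gram
determinants of the $u_i$ or of the $v_i$, so it belongs to $\F$.

Multiply $f$ by a holomorphic function so that its Wronskian is
constant.  Then $\prod h_j$ is constant.  Each $\partial\log h_j$ is thus
a combination of the $\partial\log\gamma_i$ with constant coefficients,
and $y\,\partial\log h_j\in\F$.  The operator
\[
  (\partial-\partial\log h_s)\cdots(\partial-\partial\log h_{-r})
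  =\partial^l+p_1\partial^{l-1}+\dots+p_l
\]
kills the $l$ independent holomorphic components of $f$.  So the $p_k$
are holomorphic, and $y^kp_k\in\F$.  By Proposition \ref{key} they
vanish, and $f$ is a polynomial in $z$.  Consequently $\gamma_j/\rho$ is
a rational function of $x$ and $y$.  By Lemma \ref{xy} it is constant.

Equation (\ref{toda}) now says that the second differences of these
constants equal $\kappa$.  Since $\gamma_{-r-1}=\gamma_s=0$, we get
\[
  \gamma_j/\rho=\tfrac12\kappa\,(j+r+1)(j-s)<0,\qquad-r\leq j<s .
\]
Only $\gamma_0$ and $\gamma_{-1}$ can be negative, so $r,s\leq1$.  The
relation $\gamma_0+\gamma_{-1}=-\rho$ gives $\kappa=1/2$ if $r=s=1$, and
$\kappa=2$ if $r+s=1$. $\Box$

\medskip

We return to an arbitrary conformal solution $\varphi$.  The closure of
its orbit contains a recurrent conformal solution $\varphi_\infty$, so
$\kappa=1/2$ or $\kappa=2$.  In the first case (\ref{gauss}) forces
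$|u|^2=|v|^2=1/2$ and $\N'u=\N''v=0$.  The surface is totally real and
totally geodesic.

\begin{lemma}\label{last}
  If $\kappa=2$, then $\varphi$ is holomorphic or antiholomorphic.
\end{lemma}

{\it Proof.}  Composing with an antiholomorphic isometry if necessary,
we may suppose that $\varphi_\infty$ is holomorphic.  By (\ref{gauss})
it is a totally geodesic $\C H^1$.  Suppose that $v\not\equiv0$.  Since
$\N'v=0$ and $|\N''v|^2\leq6|v|^2$, the form $v$ has no zeros, and
$\log|v|$ has bounded gradient.

Choose $\varphi_k\to\varphi_\infty$ in the orbit of $\varphi$, with forms
$u^k$ and $v^k$, and put
\[
  \varepsilon_k=|v^k|(i)\to0,\qquad\beta_k=v^k/\varepsilon_k,\qquad
  \sigma_k=\N'u^k/\varepsilon_k .
\]
By the gradient bound and (\ref{gauss}), $\beta_k$ and $\sigma_k$ are
locally uniformly bounded.  From (\ref{ricci}) and $|u|^2+|v|^2=1$ we
get
\begin{gather*}
  \N'\beta_k=0,\qquad\N''\sigma_k=-3\varepsilon_k|\beta_k|^2u^k,\\
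  (\beta_k,u^k)=0,\qquad
  (\sigma_k,u^k)=-\varepsilon_k(\beta_k,\N''\beta_k).
\end{gather*}
By the interior estimates for the Cauchy--Riemann operator, a
subsequence converges smoothly.  The limits $\beta$ and $\sigma$ take
values in the normal bundle of $\varphi_\infty$, and
\[
  \N'\beta=0,\qquad\N''\sigma=0,\qquad|\beta|(i)=1,\qquad
  |\sigma|^2+|\N''\beta|^2=6|\beta|^2 .
\]

We have $\rho=1/(4y^2)$, and the normal bundle
$\mathrm{Hom}(L_0,\C^{n-1})$ has an orthogonal holomorphic frame of
squared length $1/y$.  So there are holomorphic maps
$B,C:\U\to\C^{n-1}$, with $B\not\equiv0$, such that
\[
  |\beta|^2=y^3|B|^2,\qquad|\sigma|^2=y^3|C|^2,\qquad
  |\N''\beta|^2=4y^5\,|B'+3(\partial\log y)B|^2 .
\]
Therefore
\[
  |2yB'-3iB|^2+|C|^2=6|B|^2 .
\]
By Lemma \ref{polar}, applied to $(z,B,B',C)$, this relation holds at a
point where $y=0$ and $B\neq0$.  There it reads
$9|B|^2+|C|^2=6|B|^2$, which is impossible. $\Box$

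\medskip

By Lemma \ref{last} and (\ref{gauss}), a conformal solution with
$\kappa=2$ is a totally geodesic complex curve.  We have obtained case
(3).  The K\"ahler angle is constant in all three cases (for the
Veronese sequence see \cite{BJRW}), and Theorem \ref{thB} is proved.

\bigskip

\noindent
{\bf Examples}

\begin{enumerate}
\item Take $n=2$, $r_l^2=1/3$, and for the $\zeta_l$ the cube roots of
  unity.  Case (2) of Theorem \ref{thB} gives the Clifford torus.  So
  the inequality of Theorem \ref{thA} cannot be made strict.

\item The curve $z\mapsto[1:z:z^2:\cdots]$, $|z|<1$, has the potential
  $-\log(1-|z|^2)$.  It is a holomorphic isometric immersion of a
  hyperbolic plane into the projective space of $\ell^2$ \cite{Ca}.  So
  Theorem \ref{thA} fails in infinite dimension.

\item Mok's map $z\mapsto(\sqrt z,i\sqrt z)$ from $\U$ to $\U\times\U$
  is a holomorphic isometric immersion which is not totally geodesic
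  \cite{Mo}.  So case (3) does not extend to noncompact spaces of higher
  rank.  The Schwarzian derivative $q=3/(8z^2)$ of its first component
  is not zero, although $y^2q$ is a rational function of the jet.  Thus
  recurrence is needed in Proposition \ref{key}.
\end{enumerate}

\section{Appendix}

We prove Lemma \ref{pos} for $\tau=\tau_0$.  The other case follows by a
shift of the indices.  The construction is that of the semi-infinite
wedge representation, written out so that only finite sums occur.

The content $c$ of a box of a Young diagram is its column number minus
its row number.  To a diagram $Y$ we attach the function
\[
  h_Y=\tau(z,\bar z)\prod_{\text{boxes of }Y}\gamma_c ,
\]
and we keep only the diagrams with $h_Y\not\equiv0$.  They are stable
under union and under passage to subdiagrams.  We have
\begin{equation}\label{young}
  \partial\db\log h_Y=\sum_{\text{addable boxes}}\gamma_c\
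  -\sum_{\text{removable boxes}}\gamma_c .
\end{equation}
Indeed, this holds for the empty diagram.  When a box of content $c$ is
added, both sides change by $\gamma_{c+1}-2\gamma_c+\gamma_{c-1}$, the
left side because of (\ref{toda}).

Write $Y\to Y'$ if $Y'$ is obtained from $Y$ by adding one box.  On the
finite combinations of orthogonal symbols $e_Y$ with $|e_Y|^2=h_Y$,
define a connection by
\[
  \N_ze_Y=(\partial\log h_Y)\,e_Y+\sum_{Y\to Y'}e_{Y'},\qquad
  \N_{\bar z}e_Y=-\sum_{Y''\to Y}\frac{h_Y}{h_{Y''}}\,e_{Y''} .
\]
It preserves the Hermitian product.  To see that it is flat, compare the
coefficients of $\N_{\bar z}\N_ze_Y$ and $\N_z\N_{\bar z}e_Y$.
\begin{enumerate}
\item If $Y''\to Y$, both coefficients of $e_{Y''}$ equal
  $-\partial h_Y/h_{Y''}$.
\item If $\tilde Y\neq Y$ is obtained by removing a box of content $c$
  and adding another box, both coefficients of $e_{\tilde Y}$ equal
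  $-\gamma_c$.  One comes from $Y\cup\tilde Y$ and the other from
  $Y\cap\tilde Y$.
\item The coefficients of $e_Y$ agree by (\ref{young}).
\end{enumerate}
There are no other terms.  Since $\N_{\bar z}e_\emptyset=0$ and
$|e_\emptyset|^2=\tau$, we obtain
\[
  \partial^j\db^k\tau=\bigl(\N_z^je_\emptyset,\ \N_z^ke_\emptyset\bigr).
\]
For bounded $j$ and $k$ this computation involves finitely many
diagrams, so it is valid on a dense open set.  There the matrix
$(\partial^j\db^k\tau)$ is a Gram matrix.  By continuity it is positive
semidefinite at $z=0$, which proves the lemma. $\Box$

\end{document}
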